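\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hd}{\hat{d}}
\newcommand{\Explore}{\texttt{Explore}}

\title{Halving the Thorup--Zwick stretch with non-constant query time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an undirected graph with $n$ vertices, $m$ edges and non-negative real weights, and write $\mu=m/n$. Kadria and Roditty [ISAAC'25] asked for which $k$ there is a distance oracle with stretch $k$, space $\Ot(m+n^{1+1/k})$ and query time $\Ot(\mu n^{1/k})$. Such oracles were known for $k\le5$. For large $k$ the best stretch, due to Chechik, Lifshitz, Kadria and Roditty [2026], was $\frac65k+7$, with $\Ot(mn^{1/k})$ space and $\Ot(n^{1/k})$ query time. We show that the answer is every $k$.
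\begin{itemize}
\item \textbf{Weighted graphs.} For all integers $1\le c<k$ we obtain stretch $\lfloor\frac{k}{c+1}\rfloor+\lceil\frac{k}{c+1}\rceil$ with $\Ot(m+n^{1+1/k})$ space and $\Ot(\mu n^{c/k})$ query time. For $c=1$ the stretch is exactly $k$. Kadria and Roditty obtained $2k-1-4c$ with the same resources.
\item \textbf{Linear space.} For every fixed $k\ge2$ we obtain stretch $2k-1$ with $O(m)$ space and $\Ot(m^{1/k})$ query time. In sparse graphs the previous stretch was $4k-5$.
\item \textbf{Unweighted graphs.} We obtain a $(k,2k-2)$-approximation with $\Ot(n^{1+1/k})$ space and $\Ot(n^{1/k})$ query time, at any density.
\end{itemize}
The main tool is a family of landmarks that we call \emph{guards}. They are chosen after the Thorup--Zwick hierarchy, according to the radii of its bunches, and they allow a few stored bunches to stand in for all the others.
\end{abstract}

\section{Introduction}

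A \emph{distance oracle} for a weighted undirected graph $G=(V,E)$ receives two vertices $u,v$ and outputs an estimate $\hd(u,v)$ of their distance $d(u,v)$. It has \emph{stretch} $\alpha$ if $d(u,v)\le\hd(u,v)\le\alpha\, d(u,v)$ for all $u,v$. Throughout, $n=|V|$, $m=|E|$, $\mu=m/n$, and $\Ot$ hides factors polylogarithmic in $n$.

Thorup and Zwick~\cite{TZ05} achieved stretch $2k-1$ with $O(kn^{1+1/k})$ space and $O(k)$ query time. Under Erd\H{o}s' girth conjecture, smaller stretch requires more space. That lower bound only says that certain graphs cannot be compressed, so it does not apply to an oracle that may store $G$. Agarwal, Godfrey and Har-Peled~\cite{AGH11,AGH12} showed that such an oracle can do better by searching $G$ during the query. Further tradeoffs of this kind appear in~\cite{DJVW22,KR25,CLKR26}.

\subsection{Distance oracles in weighted graphs}

The main theorem of Kadria and Roditty~\cite{KR25} gives, for integers $c\ge1$ and $k\ge2c+3$, an oracle with stretch $2k-1-4c$, space $\Ot(m+n^{1+1/k})$, query time $O(\mu n^{c/k})$ and construction time $\Ot(mn^{(c+2)/k})$. They also posed the following problem.

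\begin{problem}[{\cite[Problem~1]{KR25}}]\label{P-main}
Determine the integers $k$ for which stretch $k$ is achievable with $\Ot(m+n^{1+1/k})$ space and $\Ot(\mu n^{1/k})$ query time.
\end{problem}

The cases $k=2,3$ were settled in~\cite{AGH11}, and $k=4,5$ in~\cite{KR25}. The closest subsequent work is by Chechik, Lifshitz, Kadria and Roditty~\cite{CLKR26}. They obtained stretch $\frac65k+7$ with $\Ot(n^{1/k})$ query time and $\Ot(mn^{1/k})$ space and construction time. They reached stretch $k$ for hopsets and for pairs whose shortest path has at most two edges, but not for a general oracle.

We solve Problem~\ref{P-main} for all $k$, as the case $c=1$ of the following tradeoff.

\begin{theorem}[Section~\ref{S-cor}]\label{T-main}
Let $1\le c<k$ be integers. Every weighted undirected graph has a distance oracle with stretch
\[
\Big\lfloor\frac{k}{c+1}\Big\rfloor+\Big\lceil\frac{k}{c+1}\Big\rceil ,
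\]
space $\Ot(m+n^{1+1/k})$ and query time $\Ot(\mu n^{c/k})$. Its expected construction time is $\Ot(mn^{(c+1)/k})$. For $c=1$ the stretch is $k$.
\end{theorem}

At $k=2c+3$ both this stretch and $2k-1-4c$ equal $5$. Increasing $k$ by one adds at most $1$ to ours and adds $2$ to the other, so ours is strictly smaller for all $k\ge2c+4$. The construction is also faster than that of~\cite{KR25} by a factor of $n^{1/k}$, and no bound depends on the edge weights.

Theorem~\ref{T-main} follows from a statement in which space and query time vary freely.

\begin{theorem}[Section~\ref{S-oracle}]\label{T-general}
Let $t\ge1$ be an integer, and let $1\le T\le m$ and $\Gamma\ge1$ be reals. Every weighted undirected graph has a distance oracle with space $\Ot(m+m\Gamma/T)$, query time $\Ot(T)$ and expected construction time $\Ot(m\Gamma+nT)$, whose stretch is
\begin{enumerate}[(a)]
\item $2t$, if $\Gamma^t\ge n$;
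\item $2t+1$, if $\Gamma^t\ge m/T$.
\end{enumerate}
\end{theorem}

Thus space $m^{1+s}$ and query time $m^q$ give stretch about $2/(s+q)$. In the leading term, query time is worth as much as space.

For comparison, \cite{AGH12} obtained stretch $4t-1$ with $O(m+(n/b)^{1+1/t})$ space and $O(\mu b)$ query time, for $1\le b\le n$. Part (b) with $T=\mu b$ and $\Gamma=(n/b)^{1/t}$ gives stretch $2t+1$ with the same resources, up to logarithmic factors. We single out two further settings.

\begin{corollary}[Section~\ref{S-cor}]\label{C-linear}
For every fixed integer $k\ge2$ there is a distance oracle with stretch $2k-1$, space $O(m)$, query time $\Ot(m^{1/k})$ and expected construction time $\Ot(m^{1+1/k})$.
\end{corollary}

For $m=O(n)$ this is the Thorup--Zwick tradeoff with the factor $n^{1/k}$ moved from the space to the query time. The oracle of~\cite{AGH12} has stretch $4k-5$ in this setting. The next corollary uses exactly the space and query time of~\cite{CLKR26}.

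\begin{corollary}[Section~\ref{S-cor}]\label{C-fast}
For every integer $k\ge2$ there is a distance oracle with stretch $2\lceil k/2\rceil\le k+1$, space $\Ot(mn^{1/k})$, query time $\Ot(n^{1/k})$ and expected construction time $\Ot(mn^{2/k})$.
\end{corollary}

\subsection{Distance oracles in unweighted graphs}

An oracle is an \emph{$(\alpha,\beta)$-approximation} if $d(u,v)\le\hd(u,v)\le\alpha\,d(u,v)+\beta$. In unweighted graphs an additive error removes the dependence on $m$. With $\Ot(n^{1+1/k})$ space and $\Ot(n^{1/k})$ query time, \cite{KR25} obtained a $(2k-5,6)$-approximation and~\cite{CLKR26} obtained a $(\frac65k+O(1),O(k))$-approximation. We bring the multiplicative term down to $k$.

\begin{theorem}[Section~\ref{S-unweighted}]\label{T-unweighted}
Let $k\ge2$ be an integer. Every unweighted undirected graph has a $(k,2k-2)$-approximation oracle with space $\Ot(n^{1+1/k})$, query time $\Ot(n^{1/k})$ and expected construction time $\Ot(mn^{2/k})$.
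\end{theorem}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
Space & Query & Stretch & Construction & Reference\\ \hline\hline
$m+n^{1+1/k}$ & $\mu n^{1/k}$ & $2k-5$ & $mn^{3/k}$ & \cite{KR25}\\
 & & $k$ & $mn^{2/k}$ & Theorem~\ref{T-main}\\ \hline
$m+n^{1+1/k}$ & $\mu n^{c/k}$ & $2k-1-4c$ & $mn^{(c+2)/k}$ & \cite{KR25}\\
 & & $\lfloor\frac k{c+1}\rfloor+\lceil\frac k{c+1}\rceil$ & $mn^{(c+1)/k}$ & Theorem~\ref{T-main}\\ \hline
$mn^{1/k}$ & $n^{1/k}$ & $\frac65k+7$ & $mn^{1/k}$ & \cite{CLKR26}\\
 & & $2\lceil k/2\rceil$ & $mn^{2/k}$ & Corollary~\ref{C-fast}\\ \hline
$m$ & $m^{1/k}$ & $4k-5$ (for $m=O(n)$) & -- & \cite{AGH12}\\
 & & $2k-1$ & $m^{1+1/k}$ & Corollary~\ref{C-linear}\\ \hline\hline
$n^{1+1/k}$ & $n^{1/k}$ & $(\frac65k+O(1),O(k))$ & $mn^{1/k}$ & \cite{CLKR26}\\
(unweighted) & & $(k,2k-2)$ & $mn^{2/k}$ & Theorem~\ref{T-unweighted}\\ \hline
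\end{tabular}
\caption{Previous and new oracles. Polylogarithmic factors are omitted.}\label{tab}
\end{table}

\subsection{What remains open}

Table~\ref{tab} lists the results. Our stretch-$k$ oracle takes $\Ot(mn^{2/k})$ time to build, whereas the oracle of~\cite{CLKR26} takes $\Ot(mn^{1/k})$. We therefore do not improve their algorithm for $n$-pairs shortest paths, and stretch $k$ with $\Ot(mn^{1/k})$ construction time remains open. We also prove no lower bound, so we do not claim that stretch $k$ is optimal for the resources of Problem~\ref{P-main}.

Section~\ref{S-prel} fixes notation and proves two standard lemmas, and Section~\ref{S-over} outlines the argument. Section~\ref{S-weighted} introduces guards and proves the results for weighted graphs. Section~\ref{S-unweighted} treats unweighted graphs.

\section{Preliminaries}\label{S-prel}

Edge weights are non-negative reals, and a word holds a real number or a vertex name. We assume that $G$ is connected and that $m\ge n\ge2$. Otherwise we record the component of every vertex, join the components by bridges, and duplicate an edge. Dictionaries are balanced search trees. Randomness is used only in the construction. All stretch, space and query bounds hold in the worst case.

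In Theorem~\ref{T-general} we may replace $\Gamma$ by $\max(\Gamma,2)$, and then $t$ by $\min(t,\lceil\log_2m\rceil)$. This preserves the hypothesis and does not increase the stretch. So we assume $t=O(\log n)$, and $\Ot$ absorbs powers of $t$.

The \emph{volume} of a set $Q\subseteq V$ is $\vol(Q)=\sum_{z\in Q}(\deg(z)+\mu)$. Thus $\vol(V)=3m$ and $|Q|\le\vol(Q)/\mu$. We write $N(Q)$ for the set of neighbors of vertices of $Q$. A function $f:V\to\mathbb R$ is \emph{Lipschitz} if $|f(y)-f(z)|\le d(y,z)$ for all $y,z$.

All our searches are instances of the truncated Dijkstra search of~\cite{TZ05}. The procedure $\Explore(u,f)$ runs Dijkstra's algorithm from $u$, but scans the edges of an extracted vertex $z$ only if its label $\ell(z)$ is smaller than $f(z)$.

\begin{lemma}\label{L-explore}
Let $f$ be Lipschitz and computable in $\Ot(1)$ time, and let $Q=\{z\mid d(u,z)<f(z)\}$. Then $\Explore(u,f)$ scans exactly $Q$, labels the set $X=\{u\}\cup Q\cup N(Q)$, and takes $\Ot(1+\vol(Q))$ time. Every label satisfies $\ell(z)\ge d(u,z)$. Equality holds if all vertices before $z$ on some shortest path from $u$ to $z$ lie in $Q$. In particular it holds on $Q\cup\{u\}$.
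\end{lemma}
\begin{proof}
If $z\in Q$ and $y$ lies on a shortest path from $u$ to $z$, then
\[
d(u,y)=d(u,z)-d(y,z)<f(z)-d(y,z)\le f(y),
\]
so $y\in Q$. Consider Dijkstra's algorithm on the digraph that keeps only the edges leaving vertices of $Q$. It extracts each $z\in Q$ with label $d(u,z)<f(z)$. It extracts any other vertex $z$ with a label of at least $d(u,z)\ge f(z)$. Hence this run is identical to $\Explore(u,f)$, and all the claims follow.
\end{proof}

We use a hierarchy of non-empty sets $A_0\supseteq A_1\supseteq\dots\supseteq A_{t-1}$. Unlike in~\cite{TZ05}, $A_0$ is already a sample of $V$. Let $p_j(u)$ be a vertex of $A_j$ nearest to $u$, and let $h_j(u)=d(u,p_j(u))$. Each $h_j$ is Lipschitz. The \emph{ball} and the \emph{bunches} of $u$ are
\[
B(u)=\{z\in V\mid d(u,z)<h_0(u)\},\qquad
B_j(u)=\{w\in A_{j-1}\mid d(u,w)<h_j(u)\}\quad(1\le j<t).
\]
The next lemma combines the degree-proportional sampling of~\cite{AGH12} with the sampling of~\cite{TZ05}.

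\begin{lemma}\label{L-hierarchy}
Given $1\le T\le m$ and $\Gamma\ge1$, we can compute in $\Ot(m\Gamma+nT)$ expected time a hierarchy, all values $p_j(u)$ and $h_j(u)$, and all bunches with their distances, such that:
\begin{enumerate}[(i)]
\item $|A_0|=O((m/T)\log n)$, and $\vol(B(u))\le T$ for every $u$;
\item $|B_j(u)|=O(\Gamma\log n)$ for every $u$ and every $1\le j<t$;
\item $|A_{t-1}|=O(1+|A_0|/\Gamma^{t-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each $z$ in $A_0$ independently with probability $\min(1,4\vol(\{z\})\ln n/T)$. The expected size is at most $12(m/T)\ln n$. Fix $u$, sort $V$ by distance from $u$, and take the shortest prefix whose volume exceeds $T$. This prefix contains a vertex of $A_0$ with probability at least $1-n^{-4}$. In that case $B(u)$ lies in a shorter prefix, so $\vol(B(u))\le T$. By Markov's inequality and a union bound, (i) holds with constant probability. We test it with $n$ searches, each aborted when its volume would exceed $T$, and we resample if it fails.

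Fix one vertex of $A_0$ and keep it in every level. Every other vertex of $A_{j-1}$ enters $A_j$ independently with probability $1/\Gamma$. In the order of $A_{j-1}$ by distance from $u$, all of $B_j(u)$ precedes the first vertex of $A_j$. So $|B_j(u)|$ has expectation at most $\Gamma$, and it exceeds $4\Gamma\ln n+1$ with probability at most $n^{-4}$. Also, the expectation of $|A_{t-1}|$ is at most $1+|A_0|/\Gamma^{t-1}$. Hence (ii) and (iii) hold with constant probability, and we resample otherwise.

One run of Dijkstra's algorithm per level gives $p_j$ and $h_j$. The calls $\Explore(w,h_j)$ for $w\in A_{j-1}$ give the bunches of level $j$. They scan a total volume of $\sum_u\vol(\{u\})|B_j(u)|$, whose expectation is at most $3m\Gamma$.
\end{proof}

\section{Technical overview}\label{S-over}

Let $\{x,y\}$ be the query pair, let $\delta=d(x,y)$, and let $w=p_{j-1}(y)$. The Thorup--Zwick query rests on one alternative. Either $w\in B_j(x)$, which gives a short path, or
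\begin{equation}\label{E-TZ}
h_j(x)\le h_{j-1}(y)+\delta .
\end{equation}
Each level adds $2\delta$ to the final estimate. A larger sampling ratio $\Gamma$ means fewer levels, but the bunches then occupy about $n\Gamma$ words. We will keep the alternative~\eqref{E-TZ} while storing the bunches of only $\Ot(m/T)$ vertices. For Problem~\ref{P-main} we can then afford $\Gamma=n^{2/k}$ instead of $n^{1/k}$, which halves the stretch.

\subsection{Why the nearest landmark is not enough}

Suppose that $x$ uses the bunch of its nearest landmark $a$, much as in~\cite{AGH12}. This loses $d(x,a)$ twice. The landmark may be farther from $w$ than $x$ is, and its radius $h_j(a)$ may be smaller than $h_j(x)$. These losses occur at every level, and they can cancel the gain from the larger $\Gamma$.

The borderline vertices of~\cite{KR25} remove the first loss. The query searches a cluster around $x$ and tries every vertex that it reaches. One of these is the first vertex $z$ outside the cluster on the shortest path to $y$. The landmark of $z$ is at least as close to $z$ as $x$ is. Its radius, however, may still be too small.

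\subsection{The guard technique}

We let the radius take part in the choice of the landmark. Give a vertex $a$ the \emph{score} $h_j(a)-d(a,z)$ at $z$. This is how far the bunch of $a$ is guaranteed to reach beyond $z$. The \emph{guard} of $z$ is the landmark with the highest score at $z$. The \emph{cluster} of $x$ consists of the vertices at which $x$ scores higher than the guard.

At the borderline vertex $z$, the guard $a$ scores at least as high as $x$. So if~\eqref{E-TZ} fails, then
\[
d(z,w)\le\delta-d(x,z)+h_{j-1}(y)<h_j(x)-d(x,z)\le h_j(a)-d(a,z),
\]
and $w\in B_j(a)$. Nothing is lost in~\eqref{E-TZ}. The detour through $a$ is paid only once, when the estimate is formed. Moreover, $\Ot(m/T)$ guards suffice to give every cluster volume at most $T$. Each level has its own guards.

A vertex with a large radius can score highest from far away, which would make the detour long. We prevent this by letting a vertex compete only with vertices of nearly the same radius. The single detour then fits in the slack of the analysis, and the stretch is exactly $k$.

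In contrast, \cite{CLKR26} obtain their savings by proving growth lemmas for the standard random hierarchy. Our analysis needs only~\eqref{E-TZ}, and the saving comes from the choice of landmarks.

\section{A new tradeoff in weighted graphs}\label{S-weighted}

\subsection{New technique: guards}\label{S-guards}

Let $h:V\to\mathbb R_{\ge0}$ be Lipschitz, and let $0<\eps\le1$. We partition the vertices with $h>0$ into \emph{classes}. Repeatedly, let $R$ be the smallest remaining value of $h$, and let $K_R$ consist of the remaining vertices $u$ with $h(u)<(1+\eps)R$. We refer to the class by the number $R$. Distinct classes differ by a factor of at least $1+\eps$.

Given a set $D$ of vertices with $h>0$, define
\[
\phi_R(z)=\max\Big(\frac R4,\ \max_{a\in D\cap K_R}\big(h(a)-d(a,z)\big)\Big).
\]
This function is Lipschitz. If $\phi_R(z)>R/4$, we fix a vertex $a$ that attains the maximum and call it the \emph{guard of $z$ in class $R$}. The \emph{cluster} of $u\in K_R$ is
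\[
C(u)=\{z\in V\mid h(u)-d(u,z)>\phi_R(z)\}.
\]
It is the set scanned by $\Explore(u,h(u)-\phi_R)$. If $h(u)=0$, then $u$ has no class and $C(u)=\emptyset$.

Say that class $R$ is \emph{relevant} to $z$ if $h(u)-d(u,z)>R/4$ for some $u\in K_R$. This is necessary for $z$ to have a guard in class $R$, and for $z$ to lie in the cluster of a vertex of $K_R$.

\begin{lemma}\label{L-relevant}
Only $O(1/\eps)$ classes are relevant to any vertex.
\end{lemma}
\begin{proof}
Let $u\in K_R$ satisfy $h(u)-d(u,z)>R/4$. Since $h$ is Lipschitz,
\[
R/4<h(u)-d(u,z)\le h(z)\le h(u)+d(u,z)<2h(u)<4R .
\]
So $R$ lies between $h(z)/4$ and $4h(z)$. This interval contains at most $1+\log_{1+\eps}16$ classes.
\end{proof}

The next lemma is an analogue, for additively weighted Voronoi diagrams, of the center selection lemma of Thorup and Zwick~\cite{TZ01}. Its proof counts records in a random order, as in the analysis of Cohen's least-element lists~\cite{Coh97}.

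\begin{lemma}\label{L-guards}
Given $T\ge1$, we can compute in $\Ot(nT+m/\eps)$ expected time a set $D$ of size $O(m\log n/(\eps T))$ such that $\vol(C(u))\le T$ for every $u$. We also obtain every guard of every vertex, together with its distance from that vertex.
\end{lemma}
\begin{proof}
Start with $D=\emptyset$, and process the vertices with $h>0$ in uniformly random order. To process $u\in K_R$, compute its current cluster with $\Explore$. If $\vol(C(u))>T$, add $u$ to $D$, make $u$ the guard in class $R$ of every $z\in C(u)$, and \emph{charge} the pair $(z,R)$ for each such $z$. These are exactly the places where $\phi_R$ changes.

The functions $\phi_R$ only increase, so clusters only shrink. The cluster of a vertex becomes empty when that vertex joins $D$. Hence at the end every cluster has volume at most $T$.

We claim that each pair $(z,R)$ is charged at most $H_n=\sum_{i=1}^n1/i$ times in expectation. Let $Z$ be the set of unprocessed $u\in K_R$ for which, currently, $z\in C(u)$ and $\vol(C(u))>T$. The set $Z$ never gains an element, and $(z,R)$ is charged exactly when a member of $Z$ is processed. Condition on the history and on the event that the next vertex belongs to $Z$. That vertex is then uniform in $Z$. Sort $Z$ by non-increasing score $h(u)-d(u,z)$. If the $i$-th member is chosen, then $\phi_R(z)$ becomes its score, and at most $i-1$ members stay in $Z$. By induction on $s$, the expected number of future charges from a state with $|Z|\le s$ is at most $H_s$, because
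\[
1+\frac1s\sum_{i=1}^sH_{i-1}=H_s,\qquad H_0=0 .
\]
This proves the claim.

Let $W$ be the total volume of the clusters of the vertices of $D$, each measured just before that vertex was added. Only relevant classes are charged, so the claim and Lemma~\ref{L-relevant} give $\mathbb E[W]=O(\vol(V)H_n/\eps)=O(m\log n/\eps)$. We have $|D|\le W/T$, and the running time is $\Ot(nT+W)$. By Markov's inequality, an expected constant number of attempts gives a set of the required size.
\end{proof}

\subsection{The oracle}\label{S-oracle}

We now prove Theorem~\ref{T-general}. The oracle has an \emph{even} variant for part (a) and an \emph{odd} variant for part (b). Let $\alpha=2t$ in the even variant and $\alpha=2t+1$ in the odd variant.

\subsubsection{Storage.}

Build the hierarchy of Lemma~\ref{L-hierarchy}. For each $1\le j<t$, apply Lemma~\ref{L-guards} with $h=h_j$ and $\eps=1/(12t)$. Denote the resulting set, functions and clusters by $D_j$, $\phi_{j,R}$ and $C_j(\cdot)$. The oracle stores:
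\begin{enumerate}
\item the graph $G$;
\item for every vertex $z$ and every level $j$, the values $p_j(z)$ and $h_j(z)$, and for $j\ge1$ also the class of $z$ and its guards with their distances from $z$;
\item for every $1\le j<t$ and every $a\in A_0\cup D_j$, the bunch $B_j(a)$ with its distances from $a$;
\item the distances for all pairs in $V\times A_{t-1}$ (even variant) or in $A_0\times A_{t-1}$ (odd variant).
\end{enumerate}

\begin{lemma}\label{L-space}
Apart from the $O(m)$ words for $G$, the oracle occupies $O(t^2n+t^2(m/T)\Gamma\log^2n)$ words. Its expected construction time is $\Ot(m\Gamma+nT)$.
\end{lemma}
\begin{proof}
Item 2 takes $O(t)$ words per vertex and level, by Lemma~\ref{L-relevant}. In item 3, each level has $O(t(m/T)\log n)$ bunches, each of size $O(\Gamma\log n)$.

For item 4 we use Lemma~\ref{L-hierarchy}(iii). In the even variant $n\le\Gamma^t$. Hence $|A_{t-1}|=O(\Gamma)$ and $n|A_{t-1}|=O(n+|A_0|\Gamma)$. In the odd variant $|A_0|=O(\Gamma^t\log n)$. Hence $|A_{t-1}|=O(\Gamma\log n)$ and $|A_0||A_{t-1}|=O((m/T)\Gamma\log^2n)$.

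Item 4 is computed by running Dijkstra's algorithm from each vertex of $A_{t-1}$, in $\Ot(m\Gamma)$ time. Lemmas~\ref{L-hierarchy} and~\ref{L-guards} account for the rest.
\end{proof}

\subsubsection{Query algorithm.}

Let $u,v$ be the query. For $x\in\{u,v\}$, put $Q_0(x)=B(x)$, and put $Q_j(x)=C_j(x)$ for $1\le j<t$. Search each of these sets with $\Explore$. For the ball, $f$ is the constant $h_0(x)$. Let $X_j(x)$ be the labeled set and $\ell_j^x$ the labels. If $Q_j(x)$ is empty, then $X_j(x)=\{x\}$.

The query returns the minimum of the following candidates, over both orders $(x,y)\in\{(u,v),(v,u)\}$.
\begin{enumerate}[(Q1)]
\item For $0\le j<t$ and $z\in X_j(x)\cap X_0(y)$: the value $\ell_j^x(z)+\ell_0^y(z)$.
\item For $1\le j<t$, with $w=p_{j-1}(y)$ and $a=p_0(x)$, if $w\in B_j(a)$: the value $h_0(x)+d(a,w)+h_{j-1}(y)$.
\item For $1\le j<t$, with $w=p_{j-1}(y)$, and for every $z\in X_j(x)$ that has a level-$j$ guard $a$ in the class of $x$, if $w\in B_j(a)$: the value $\ell_j^x(z)+d(z,a)+d(a,w)+h_{j-1}(y)$.
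\item With $w=p_{t-1}(y)$: in the even variant, the value $d(x,w)+h_{t-1}(y)$; in the odd variant, for every $z\in X_0(x)$, the value $\ell_0^x(z)+h_0(z)+d(p_0(z),w)+h_{t-1}(y)$.
\end{enumerate}

\begin{lemma}\label{L-time}
The query takes $\Ot(T)$ time, and $\hd(u,v)\ge d(u,v)$.
\end{lemma}
\begin{proof}
There are $2t$ searches, each of volume at most $T$, and each labels $O(T)$ vertices. Every candidate is evaluated with $O(1)$ dictionary lookups. By the triangle inequality, every candidate is at least $d(u,v)$.
\end{proof}

\subsubsection{Stretch.}

Fix a shortest path $P$ between $u$ and $v$. For $z\in P$ and any vertices $a,w$ we have $d(a,w)\le d(a,z)+d(z,y)+d(y,w)$, and therefore
\begin{equation}\label{E-detour}
d(x,z)+d(z,a)+d(a,w)+d(w,y)\le d(u,v)+2d(z,a)+2d(w,y).
\end{equation}

We isolate what the analysis needs from the searches, so that Section~\ref{S-unweighted} can reuse it. Let $\delta\ge d(u,v)$. The query is \emph{$\delta$-good} if, for both orders $(x,y)$ and every $0\le j<t$, there is a \emph{borderline vertex} $z\in P\cap X_j(x)$ with $\ell_j^x(z)=d(x,z)$ that satisfies the following, where $\lambda=\delta-d(z,y)$:
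\begin{enumerate}[(B1)]
\item $\lambda\le\delta-h_0(y)$;
\item if $j=0$, then $h_0(x)\le\lambda$;
\item if $j\ge1$ and $x$ lies in class $R$ of level $j$, then $\phi_{j,R}(z)\ge h_j(x)-\lambda$.
\end{enumerate}
In weighted graphs we will have $\delta=d(u,v)$, and then $\lambda$ is simply $d(x,z)$.

\begin{lemma}\label{L-borderline}
Either $\hd(u,v)=d(u,v)$, or the query is $d(u,v)$-good.
\end{lemma}
\begin{proof}
Assume that $\hd(u,v)>d(u,v)$. Walk along $P$ from $x$, and let $z$ be the first vertex outside $Q_j(x)$, or $z=y$ if there is none. By Lemma~\ref{L-explore}, $z\in X_j(x)$ and its label is exact. If $z=y$ or $z\in B(y)$, then $z$ also has an exact label in $X_0(y)$, and (Q1) yields $d(u,v)$. This contradicts the assumption.

So $z\notin B(y)$, which is (B1). Also $z\ne y$, so $z\notin Q_j(x)$. This is (B2) for $j=0$ and (B3) for $j\ge1$.
\end{proof}

Now suppose that the query is $\delta$-good. Conditions (B1) and (B2) for $j=0$ give
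\begin{equation}\label{E-base}
h_0(u)+h_0(v)\le\delta ,
\end{equation}
which is the ball--vicinity inequality of~\cite{AGH12}. Define
\[
h^*=\min(h_0(u),h_0(v)),\qquad \eta=\max(h^*,\delta/3),\qquad r_j=j\delta+\eta .
\]
By~\eqref{E-base} we have $\delta/3\le\eta\le\delta/2$. Also $0\le\eta-h^*\le\delta/3$. The following lemma is the alternative~\eqref{E-TZ}, obtained without storing the bunch of $x$.

\begin{lemma}\label{L-step}
Suppose that the query is $\delta$-good, that $1\le j<t$, and that $h_{j-1}(y)\le r_{j-1}$. Then $h_j(x)\le r_j$ or $\hd(u,v)\le d(u,v)+(2j+1)\delta$.
\end{lemma}
\begin{proof}
Assume that $h_j(x)>r_j$, and let $w=p_{j-1}(y)$. We find $z\in P$ and a vertex $a$ such that the query evaluates the left side of~\eqref{E-detour}, and
\begin{equation}\label{E-near}
d(z,a)\le\tfrac76\delta-h^* .
\end{equation}

\emph{Case 1: $h_j(x)>r_j+2\delta$.} Let $z=x$ and $a=p_0(x)$. By~\eqref{E-base}, $d(x,a)=h_0(x)\le\delta-h^*$, which gives~\eqref{E-near}. Since $h_j$ is Lipschitz,
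\[
d(a,w)\le d(a,x)+d(x,y)+d(y,w)\le2\delta+r_{j-1}=r_j+\delta<h_j(x)-\delta\le h_j(a).
\]
So $w\in B_j(a)$, and (Q2) evaluates the candidate.

\emph{Case 2: $r_j<h_j(x)\le r_j+2\delta$.} As $h_j(x)>0$, the vertex $x$ lies in some class $R\le h_j(x)$ of level $j$. Let $z$ be the borderline vertex for $x$ and $j$. We have $h_j(x)>r_j\ge\frac43\delta$, so (B3) gives
\[
\phi_{j,R}(z)\ge h_j(x)-\lambda\ge h_j(x)-\delta>h_j(x)/4\ge R/4 .
\]
Hence $z$ has a guard $a$ in class $R$, and
\begin{equation}\label{E-score}
h_j(a)-d(a,z)\ge h_j(x)-\lambda .
\end{equation}
It follows that
\[
d(z,w)\le d(z,y)+r_{j-1}=r_j-\lambda<h_j(x)-\lambda\le h_j(a)-d(a,z).
\]
So $d(a,w)<h_j(a)$, that is, $w\in B_j(a)$, and (Q3) evaluates the candidate.

It remains to check~\eqref{E-near}. Since $1\le j\le t-1$, we have $t\ge2$ and $h_j(x)\le(t+\frac32)\delta\le2t\delta$. The vertices $a$ and $x$ are in the same class, so $h_j(a)-h_j(x)\le\eps R\le2t\eps\delta=\delta/6$. By~\eqref{E-score} and (B1),
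\[
d(a,z)\le\lambda+\delta/6\le\tfrac76\delta-h^* .
\]

In both cases, \eqref{E-detour} and~\eqref{E-near} give
\[
\hd(u,v)-d(u,v)\le2\big(\tfrac76\delta-h^*\big)+2r_{j-1}=\big(2j+\tfrac13\big)\delta+2(\eta-h^*)\le(2j+1)\delta .\qedhere
\]
\end{proof}

\begin{lemma}\label{L-stretch}
If the query is $\delta$-good, then $\hd(u,v)\le d(u,v)+(\alpha-1)\delta$.
\end{lemma}
\begin{proof}
One endpoint has $h_0=h^*\le r_0$. Apply Lemma~\ref{L-step} for $j=1,\dots,t-1$, exchanging the endpoints after each step. If its second alternative ever holds, we are done, since $2j+1\le2t-1\le\alpha-1$. Otherwise some endpoint $y$ has $h_{t-1}(y)\le r_{t-1}=(t-1)\delta+\eta$. Let $x$ be the other endpoint.

In the even variant, (Q4) gives
\[
\hd(u,v)\le d(u,v)+2h_{t-1}(y)\le d(u,v)+2(t-1)\delta+2\eta\le d(u,v)+(2t-1)\delta .
\]

In the odd variant, we first find $z\in P\cap X_0(x)$ with an exact label and with $h_0(z)\le\delta-\eta$. If $h_0(x)\le\delta-\eta$, take $z=x$. Otherwise, \eqref{E-base} gives $h^*\le h_0(y)<\eta$. This forces $\eta=\delta/3$, so $h_0(y)<\delta/3$ and $h_0(x)>2\delta/3$. Take $z$ to be the borderline vertex for $x$ and $j=0$. By (B2),
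\[
d(z,y)=\delta-\lambda\le\delta-h_0(x)<\delta/3 .
\]
Hence $h_0(z)\le d(z,y)+h_0(y)<2\delta/3=\delta-\eta$, as required. Now (Q4) and~\eqref{E-detour}, with $a=p_0(z)$ and $w=p_{t-1}(y)$, give
\[
\hd(u,v)\le d(u,v)+2(\delta-\eta)+2\big((t-1)\delta+\eta\big)=d(u,v)+2t\delta .\qedhere
\]
\end{proof}

Lemmas~\ref{L-borderline} and~\ref{L-stretch} give $\hd(u,v)\le\alpha\,d(u,v)$. Together with Lemmas~\ref{L-space} and~\ref{L-time}, this proves Theorem~\ref{T-general}.

\subsection{Consequences}\label{S-cor}

\begin{proof}[Proof of Theorem~\ref{T-main}]
Take $T=\mu n^{c/k}$ and $\Gamma=n^{(c+1)/k}$. Then $m/T=n^{1-c/k}$, $m\Gamma/T=n^{1+1/k}$ and $nT\le m\Gamma$. Write $k=t(c+1)+r$ with $0\le r\le c$. Since $c<k$, we have $t\ge1$. If $r=0$, then $\Gamma^t=n$, and Theorem~\ref{T-general}(a) gives stretch $2t$. If $r>0$, then $\Gamma^t=n^{1-r/k}\ge m/T$, and Theorem~\ref{T-general}(b) gives stretch $2t+1$. In both cases the stretch equals $\lfloor k/(c+1)\rfloor+\lceil k/(c+1)\rceil$.
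\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-linear}]
Take $t=k-1$, $\Gamma=m^{1/k}$ and $T=\Gamma\log^2n$. We have $T\le m$ unless $n$ is bounded by a constant. Since $m/T\le m^{1-1/k}=\Gamma^t$, Theorem~\ref{T-general}(b) gives stretch $2k-1$. By Lemma~\ref{L-space} the space is $O(k^2m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-fast}]
Apply Theorem~\ref{T-general}(a) with $T=n^{1/k}$, $\Gamma=n^{2/k}$ and $t=\lceil k/2\rceil$.
\end{proof}

\section{Distance oracles in unweighted graphs}\label{S-unweighted}

We now prove Theorem~\ref{T-unweighted}. The graph may be too large to store, so the query cannot step out of a cluster. It stops at the last vertex inside instead, which increases $\delta$ by $2$. We may assume $k=O(\log n)$.

\subsection{Storage}

Build the oracle of Section~\ref{S-oracle} with $T=\mu n^{1/k}$, $\Gamma=n^{2/k}$ and $t=\lfloor k/2\rfloor$. Use the even variant if $k$ is even and the odd variant otherwise, so that $\alpha=k$. Each set $Q_j(x)$ has at most $T/\mu=n^{1/k}$ vertices. For every $x$ and $j$, store $Q_j(x)\cup\{x\}$ with the exact distances from $x$. Then discard $G$.

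By Lemma~\ref{L-space}, the space is $\Ot(n^{1+1/k})$. The additional searches take $\Ot(nT)$ time, so the construction time remains $\Ot(mn^{2/k})$.

\subsection{Query algorithm}

Let $X_j(x)$ now be the stored set $Q_j(x)\cup\{x\}$, with the stored distances as labels. Return the minimum of the candidates (Q1)--(Q4). This takes $\Ot(n^{1/k})$ time, and the result is at least $d(u,v)$.

\begin{lemma}\label{L-unweighted}
Either $\hd(u,v)=d(u,v)$, or the query is $(d(u,v)+2)$-good.
\end{lemma}
\begin{proof}
Assume that $\hd(u,v)>d(u,v)$, and let $\delta=d(u,v)+2$. Walk along $P$ from $x$ for as long as the path stays in $X_j(x)$, and let $z$ be the last vertex reached. Then $\lambda=\delta-d(z,y)=d(x,z)+2$.

We have $z\notin X_0(y)$, since otherwise (Q1) yields $d(u,v)$. So $z\notin B(y)$, which is (B1). Also $z\ne y$, so $z$ has a successor $z'$ on $P$. This successor satisfies $z'\notin Q_j(x)$ and $d(x,z')=\lambda-1$.

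For $j=0$ we get $h_0(x)\le d(x,z')\le\lambda$, which is (B2). For $j\ge1$ and $x$ in class $R$, the function $\phi_{j,R}$ is Lipschitz, so
\[
\phi_{j,R}(z)\ge\phi_{j,R}(z')-1\ge h_j(x)-d(x,z')-1=h_j(x)-\lambda .
\]
This is (B3).
\end{proof}

Lemmas~\ref{L-step} and~\ref{L-stretch} use the sets $X_j(x)$ only through $\delta$-goodness and the fact that $x\in X_0(x)$ has label $0$. They therefore apply here, and give
\[
\hd(u,v)\le d(u,v)+(k-1)\big(d(u,v)+2\big)=k\,d(u,v)+2k-2 .
\]
This proves Theorem~\ref{T-unweighted}.

\end{document}
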